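\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ther}{Theorem}
\newtheorem{cor}[ther]{Corollary}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\cp{\mathbf{CP}^2}
\def\cpbar{\overline{\mathbf{CP}}^{2}}
\def\sxs{S^2\times S^2}
\def\cS{\mathcal{S}}
\def\cR{\mathcal{R}}
\def\SW{\mathrm{SW}}

\begin{document}

\title{Smooth isotopy in dimension 4 and surgery on a circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Gauge theory along a path of metrics can show that a diffeomorphism of a $4$-manifold is not smoothly isotopic to the identity. Ruberman~\cite{R1} discovered this. He started from two simply connected manifolds which have different Donaldson invariants but become diffeomorphic after adding $\cp$. On their common sum with $\cp\#2\cpbar$ he found a diffeomorphism that is isotopic to the identity topologically, but not smoothly. In this paper we replace the pair of manifolds by a single manifold, which need not be simply connected, together with a circle in it. This produces such diffeomorphisms on many more standard manifolds, and shows that their mapping class groups usually have no finite presentation.

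Let $Z$ be closed, oriented and simply connected. Write $M(Z)$ for the group of smooth isotopy classes of orientation preserving diffeomorphisms, and $T(Z)$ for the subgroup acting trivially on homology. By \cite{Pe,Qu,GGHKP}, the elements of $T(Z)$ are topologically isotopic to the identity. Let $\Z^\infty$ be the free abelian group of countably infinite rank.

For $Z=m\cp\#n\cpbar$ with $m$ even, Ruberman~\cite{R2} showed that $T(Z)$ surjects onto $\Z^\infty$ if $m\geq4$ and $n>5m$. Baraglia and Tomlin~\cite{BT}, following Qiu~\cite{Q1}, proved this for $m=2$ and $n\geq10$. Further examples, including stabilizations of arbitrary simply connected manifolds, are in \cite{BK,AR,KL}. The group $M(Z)$ is not finitely generated when $Z$ is a once-stabilized elliptic surface $E(l)$ \cite{B1,Ko,BT}; these manifolds lie on the line $b^-=5b^+$. Invariants with values in $\Z_2$ give exotic diffeomorphisms of some manifolds with odd $b^+$ \cite{B2}, and recently of $S^4$ and $K3$ \cite{KPT}. To our knowledge, the smallest closed simply connected manifold for which $T(Z)$ was known to be infinite is $2\cp\#10\cpbar$, and finite presentability of $M(Z)$ was undecided off the line just mentioned.

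Our examples arise as follows. Luttinger surgeries on a product of surfaces give a symplectic manifold with $H_1=0$. After a blow-up, surgery on one circle $\gamma$ turns it into a connected sum of projective planes. A trefoil monodromy shows that $\gamma$ is isotopic to its own reverse, and this isotopy gives a diffeomorphism of the surgered manifold. Its $1$-parameter Seiberg--Witten invariant is, modulo $2$, the ordinary invariant of the symplectic manifold.

\begin{ther}\label{main}
Let $Z=m\cp\#n\cpbar$, where $m$ is even and $2\leq m<n$.
\begin{enumerate}
\item $T(Z)$ surjects onto $\Z^\infty$.
\item If $m\geq4$, then $M(Z)$ is not finitely presented.
\end{enumerate}
Moreover, for any fixed integer value of $m-n$, both conclusions hold for all sufficiently large even $m$.
\end{ther}

Thus $2\cp\#3\cpbar$ has exotic diffeomorphisms of infinite order, and $M(4\cp\#5\cpbar)$ is not finitely presented. Wall's stable classification~\cite{W2} gives the following.

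\begin{cor}
Let $Y$ be closed, simply connected and not spin. For all sufficiently large $l$ with $b^+(Y)+l$ even, the mapping class group of $Y\#l(\sxs)$ is not finitely presented.
\end{cor}

The same surgery formula, applied to a trivial circle, gives a general form of the theorem of~\cite{R1}. It needs no second manifold and no parity condition on the invariant. The diffeomorphism is an explicit commutator.

\begin{ther}\label{stab}
Let $X$ be closed, simply connected and indefinite. Let $\bar c\neq0$ be a characteristic class of formal dimension $0$ with nonzero Seiberg--Witten invariant. If $b^+(X)=1$, assume that $\bar c^{\,2}\geq0$, and use the invariant for small perturbations. Then $T(Z)$ surjects onto $\Z^\infty$ for $Z=X\#(\sxs)$ and for $Z=X\#\cp\#\cpbar$.
\end{ther}

For $b^+(X)>1$ this overlaps with a result of Konno and Lin~\cite[Proposition 5.4]{KL}. Our proof also applies when the intersection form of $X$ has only finitely many automorphisms. The cases that remain open are described in section~\ref{disc}.

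\section{Definition of the invariants}

The closed $4$-manifolds in this section are oriented and have $H_1=0$. We identify $H^2$ with $H_2$, and $\mathrm{Spin}^c$ structures with characteristic classes. Diffeomorphisms preserve orientation and act on everything by push-forward.

\subsection{Counting solutions along a path}
The material in this subsection is due to Ruberman~\cite{R1,R3}, with the cocycle formulation of~\cite{B1} and the treatment of $b^+=2$ in~\cite{BT}.

A \emph{parameter} is a pair $h=(g,\eta)$ of a metric and a closed real $2$-form. For a characteristic class $c$ we use the equations
$$
D_A\Phi=0,\qquad (F_A+2\pi i\eta)^+=q(\Phi).
$$
The closed form $\omega=\frac{i}{2\pi}F_A-\eta$ represents $x=c-[\eta]$. Reducibles occur exactly when the $g$-self-dual part $w_c(h)$ of $x$ vanishes. This cannot happen if $x\neq0$ and $x^2\geq0$. For such an $x$, and $c$ of formal dimension $0$ on a manifold $X$, we write $\SW_X(c,x)$ for the signed count of solutions. It is independent of $x$ if $b^+(X)>1$.

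Now let $Z$ be simply connected with $b^+\geq2$, and fix a homology orientation. Let $\cS$ be the set of characteristic classes of formal dimension $-1$; they all have the same square. Put $\Pi_c=\{h\mid w_c(h)\neq0\}$. Call $h$ \emph{$c$-empty} if the equations have no solution. We use three standard facts.
\begin{enumerate}
\item[(S1)] The map $w_c$ is a homotopy equivalence from $\Pi_c$ to the cone of classes of positive square, which has the homotopy type of $S^{b^+-1}$.
\item[(S2)] For $c\in\cS$, generic parameters are $c$-empty. A path $\Gamma$ in $\Pi_c$ with $c$-empty ends has a signed count of solutions $n_c(\Gamma)$. This depends only on the homotopy class of $\Gamma$ relative to its ends, and is additive. Also $n_{fc}(f\Gamma)=\pm n_c(\Gamma)$, where the sign records the action of the diffeomorphism $f$ on the homology orientation.
\item[(S3)] Given a compact set of parameters, for all but finitely many $c\in\cS$ all of them are $c$-empty.
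\end{enumerate}
Genericity can be achieved by adding small exact forms, supported in any given open set.

Let $L$ be a convex set of nonzero classes of nonnegative square. Then $\Pi_c(L)=\{h\mid c-[\eta]\in L\}$ is a contractible subset of $\Pi_c$. We write $n_c(h,h')$ for the count along a path from $h$ to $h'$ in such a set. If $b^+\geq3$, any path in $\Pi_c$ gives the same count.

If $t$ acts trivially on homology, then $w_c(th)=w_c(h)$. Define $\SW_c(t)=n_c(\Gamma)$, where $\Gamma$ runs from a $c$-empty $h$ to $th$ and the loop $w_c(\Gamma)$ is null-homotopic. By (S1) and (S2) this is independent of $h$ and $\Gamma$, and additive in $t$. It vanishes if $t$ is isotopic to the identity, because an isotopy carries $h$ along a path of $c$-empty parameters.

\begin{lemma}\label{rank}
Any path from $h$ to $th$ in $\Pi_c(L)$ computes $\SW_c(t)$. If $\SW_c(t)\neq0$ for some $t\in T(Z)$ and some $c$ with infinite $M(Z)$-orbit, then $T(Z)$ surjects onto $\Z^\infty$.
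\end{lemma}
\begin{proof}
Let $G$ be the contractible space of maximal positive subspaces of $H^2(Z;\R)$. For a path in $\Pi_c(L)$, the loop $w_c(\Gamma)$ factors through a loop in $G\times L$, so it is null-homotopic.

Next take a path from $(g,0)$ to $(tg,0)$ with $\eta=0$, and fill its loop in $G$ by a disc. Only finitely many classes of a given square are orthogonal to a subspace in that disc. With (S3), this shows that $\SW_c(t)=0$ for almost all $c$. So we have a homomorphism $\SW\colon T(Z)\to\Z[\cS]$ to the free abelian group on $\cS$. Since $\SW_{fc}(ftf^{-1})=\pm\SW_c(t)$, the image is not supported on any finite subset of $\cS$. It is therefore free of infinite rank.
\end{proof}

Suppose that $b^+\geq3$, and fix $h$ which is $c$-empty for all $c\in\cS$. For $f\in M(Z)$ put $\phi_c(f)=n_c(h,fh)$ and $\phi(f)=\sum_c\phi_c(f)[c]\in\Z[\cS]$. Then
\begin{equation}\label{cocycle}
\phi(ff')=\phi(f)\pm f\phi(f'),
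\end{equation}
with the sign of (S2). If $fc=c$, then $\phi_c(f)$ is independent of $h$ modulo $2$. When $b^+=2$ and the classes in $\cS$ have nonnegative square, the same definition works for nonzero $c$ if we use only exact forms $\eta$.

\subsection{Surgery on a circle}\label{surg}
Let $\gamma$ be a framed circle in $X$, let $X^\circ=X\setminus(S^1\times\mathring D^3)$ be its exterior, and put
$$
Z=X_\gamma=X^\circ\cup(D^2\times S^2),\qquad S=\{0\}\times S^2 .
$$
We assume that $Z$ is simply connected, but not that $X$ is. Since $H_1(X)=0$, there is a class $B$ with $B\cdot S=1$, and $S^\perp/S=H_2(X)$. Fix a characteristic class $\bar c$ on $X$ of formal dimension $0$. Its \emph{lifts} are the characteristic classes $c\in S^\perp$ which project to it. They lie in $\cS$, and differ by even multiples of $S$. Fix also a real class $\bar x\neq0$ on $X$ with $\bar x^2\geq0$, and let $L\subset S^\perp\otimes\R$ be the line over $\bar x$.

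An \emph{exterior datum} $p$ consists of a metric on $X^\circ$ and a closed form $\eta$. Near the boundary the metric is the standard product $S^1\times S^2\times I$ and $\eta$ vanishes, and we require $\bar c-[\eta]=\bar x$ on $X$. These data form a convex set.

Fix a rotationally symmetric disc of nonnegative curvature with a cylindrical collar. A \emph{cap} $\kappa$ consists of this disc with a cylinder of any length attached, called $D$, and a $2$-form $\nu$ supported in its interior with $|\nu|\leq\epsilon$. Here $\epsilon$ is a small universal constant. We give $D\times S^2$ the product metric, with $S^2$ the unit sphere, and the perturbation $\nu$. Put $\tau(\kappa)=\int_D\nu$, so that $[\nu]=\tau S$. For each $\tau_0$, the caps with $\tau\geq\tau_0$ form a nonempty connected set, as do those with $\tau\leq\tau_0$. The parameter $p\cup\kappa$ lies in $\Pi_c(L)$ for every lift $c$.

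The next result is a relative of the formulas for surgery on a circle in \cite{OS,Q2}, and of the wall-crossing calculations in \cite{R1,R3,BK}.

\begin{proposition}\label{window}
Given a compact set of exterior data, there is a constant $C$ with the following properties, for every $p$ in the set and every lift $c$.
\begin{enumerate}
\item[(a)] If $|\tau(\kappa)-c\cdot B|\geq C$, then $p\cup\kappa$ is $c$-empty.
\item[(b)] If $\tau(\kappa_-)\leq c\cdot B-C$ and $\tau(\kappa_+)\geq c\cdot B+C$, then
$$n_c(p\cup\kappa_-,\,p\cup\kappa_+)=\pm\SW_X(\bar c,\bar x).$$
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Suppose that there is a solution. The constants below are independent of $c$ and $\kappa$. The cap has scalar curvature at least $2$, and $\epsilon$ is small, so the Weitzenb\"ock formula gives
$$
\int_Z|\Phi|^4+\int_{D\times S^2}|\Phi|^2\leq C_0\int_{X^\circ}|\Phi|^2 .
$$
By the Cauchy--Schwarz inequality on $X^\circ$, the left side is bounded. Hence $\|\omega^+\|^2$ is bounded, and so is $\|\omega^-\|^2=\|\omega^+\|^2-\bar x^2$.

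Represent $B$ by a closed form $\theta$ which is fixed on $X^\circ$, and which on the cap is a constant multiple of the area form of $S^2$. The integral of $\omega\wedge\theta$ over $X^\circ$ is bounded. On the cap $*\theta$ is pulled back from $D$, and $\omega$ has integral $x\cdot S=0$ over each sphere $\{z\}\times S^2$. Therefore
$$
\Big|\int_{D\times S^2}\omega\wedge\theta\Big|=\Big|\int_{D\times S^2}\omega^+\wedge(\theta+*\theta)\Big|\leq C_1\int_{D\times S^2}|\Phi|^2 .
$$
So $x\cdot B=c\cdot B-[\eta]\cdot B-\tau$ is bounded. Since $[\eta]\cdot B$ is bounded, (a) follows.

(b) By (a), the count does not depend on the choice of $\kappa_\pm$, and is unchanged by an exact perturbation of $p$. We may therefore stretch along $Y=S^1\times S^2$. The solutions on $Y$ form a circle $\mathbf T$ of flat connections. Positive scalar curvature makes this circle nondegenerate in the Morse--Bott sense. The Chern--Simons--Dirac functional is single-valued, and constant on $\mathbf T$, so all finite-energy solutions on $\R\times Y$ are constant.

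We use the unobstructed case of the gluing theorem for such a neck \cite[Chapter 4]{Ni}. Suppose that the finite-energy moduli spaces of the two sides are compact and regular, that one of them consists of irreducibles, and that their limit maps to $\mathbf T$ are transverse. Then, for a long neck, the moduli space of the union is regular and is identified with the fibre product, and orientations are given by excision. A parameter on one side enters as one more variable in the implicit function theorem. There are three pieces to consider, each with a cylindrical end attached.

On $X^\circ$, a reducible would give an anti-self-dual $L^2$ representative of $\bar x$, which is impossible. For generic $p$ the moduli space $\mathcal M^\circ$ is thus compact, regular and irreducible.

On $S^1\times D^3$, with a metric of positive scalar curvature, the solutions are the flat connections. They are unobstructed and map diffeomorphically onto $\mathbf T$. Hence $\mathcal M^\circ$ is identified with the moduli space of $X$. It is a finite set with signed count $\SW_X(\bar c,\bar x)$.

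On $D\times S^2$, take $\nu=\tau\nu_0$ with $\int\nu_0=1$, and let $\tau$ range over a large interval, with $D$ correspondingly long. The Weitzenb\"ock formula forces $\Phi=0$. There are no $L^2$ harmonic $2$-forms, since $H^2_c\to H^2$ is zero. So for each $\tau$ there is exactly one solution, and it has $\frac{i}{2\pi}F_A=\tau\nu_0$. It is unobstructed, because the Weitzenb\"ock formula for negative spinors shows that the Dirac operator has no cokernel. Its limiting holonomy is $e^{-2\pi i\tau}$.

Both $X^\circ$ and $D\times S^2$ have $H^1=0$, so only null-homotopic gauge transformations of $Y$ extend over them. For the fixed class $c$, the fibre product is therefore taken over the universal cover $\R$ of $\mathbf T$. The limit map of the cap is an affine isomorphism from the $\tau$-line to this cover. If the interval is large enough, each point of $\mathcal M^\circ$ matches exactly one value of $\tau$, transversely. The cap contributes the same sign at every point, which proves (b).
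\end{proof}

Let $r$ be the involution of $D^2\times S^2$ which is a reflection in each factor.

\begin{corollary}\label{modtwo}
Let $f$ be a diffeomorphism of $Z$ which preserves $L$ and a lift $c$, and let $h\in\Pi_c(L)$ be $c$-empty. If $f$ is the identity near $D^2\times S^2$, then $n_c(h,fh)$ is even. If $f$ equals $r$ there, then $n_c(h,fh)\equiv\SW_X(\bar c,\bar x)\pmod2$.
\end{corollary}
\begin{proof}
The parity does not depend on $h$, so take $h=p\cup\kappa$ with $\tau(\kappa)\ll0$. First move $p$ to $fp$, which meets no solutions by (a). In the first case we have reached $fh$. In the second, $\tau(f\kappa)=-\tau(\kappa)$, and we apply (b).
\end{proof}

\begin{lemma}\label{reverse}
Let $U\subset X$ be a connected open spin subset with $H_2(U)=0$. Suppose that $\gamma\subset U$ is null-homologous in $U$, and freely homotopic in $U$ to its reverse. Frame $\gamma$ so that the spin structure extends over $U_\gamma$. Then $H=H_2(U_\gamma)$ is an even hyperbolic plane containing $S$, and $H^\perp=H_2(X)$. There is a diffeomorphism $\rho$ of $Z$, supported in $U_\gamma$ and equal to $r$ near $D^2\times S^2$, which acts by $-1$ on $H$ and by $+1$ on $H^\perp$.
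\end{lemma}
\begin{proof}
The group $H_2(U_\gamma)$ has a basis consisting of $S$ and a capped-off surface bounded by $\gamma$. These meet once, so the form is hyperbolic, and it is even because $U_\gamma$ is spin.

Homotopic circles in a $4$-manifold are isotopic. Isotopy extension gives a diffeomorphism supported in $U$ which maps $S^1\times D^3$ to itself by a bundle map reversing $S^1$. It preserves the spin structure, so after a further isotopy it is the product of two reflections there. It then extends over $D^2\times S^2$ by $r$. An isometry of $H$ sending $S$ to $-S$ equals $-1$. For $y\in H^\perp$, the class $\rho y-y$ lies in $H\cap H^\perp=0$.
\end{proof}

\subsection{An obstruction to finite presentation}
The use of partially commutative groups in the next proof is borrowed from Cornulier's work on wreath products~\cite{Co}. Here $\phi$ is reduced modulo $2$.

\begin{lemma}\label{fp}
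Let $b^+(Z)\geq3$. Suppose that infinitely many $M(Z)$-orbits of pairs $\{c,c'\}$ of distinct classes in $\cS$ have the following property. There are commuting elements $\rho,\psi\in M(Z)$ such that $\rho$ fixes $c$ and $c'$, $\psi$ exchanges them, and
$$
\phi_c(\rho)=\phi_{c'}(\rho)=1,\qquad \phi_c(\psi^2)=0 .
$$
Then $M=M(Z)$ is not finitely presented.
\end{lemma}
\begin{proof}
Let $\cR$ be a finite union of orbits of pairs. Let $W_\cR$ be the group generated by involutions $e_c$, for $c\in\cS$, subject to $e_ce_{c'}=e_{c'}e_c$ for $\{c,c'\}\in\cR$. The direct limit of the groups $W_\cR\rtimes M$ is $\Z_2[\cS]\rtimes M$. By \eqref{cocycle}, $f\mapsto(\phi(f),f)$ is a homomorphism from $M$ to this limit. If $M$ is finitely presented, it lifts to some $W_\cR\rtimes M$.

Choose a pair as in the statement which is not in $\cR$. Killing all generators other than $e_c$ and $e_{c'}$, we obtain a homomorphism
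$$
\Theta\colon \mathrm{Stab}_M\{c,c'\}\longrightarrow(\langle e_c\rangle*\langle e_{c'}\rangle)\rtimes\langle\sigma\rangle ,
$$
where the involution $\sigma$ exchanges the two generators. The target is infinite dihedral. Its translation subgroup is generated by $z=e_c\sigma$, and $z^2=e_ce_{c'}$.

The element $\Theta(\rho)$ is a word containing each of $e_c,e_{c'}$ an odd number of times, so it is an odd power of $z^2$. Its centralizer is $\langle z\rangle$. Since $\psi$ exchanges $c$ and $c'$, it follows that $\Theta(\psi)$ is an odd power of $z$. Then $\Theta(\psi^2)$ is an odd power of $e_ce_{c'}$, so $\phi_c(\psi^2)=1$. This is a contradiction.
\end{proof}

\section{Smoothly non-isotopic diffeomorphisms}

\subsection{A commutator on a stabilized manifold}
The proof of Theorem~\ref{stab} sums the invariant over the orbit of a class, as in~\cite{R3}.

\begin{proof}[Proof of Theorem~\ref{stab}]
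Either choice of $Z$ is obtained by surgery on a trivial circle $\gamma$. The new summand has two rulings, with fibre classes $S$ and $S'$. They are exchanged by a diffeomorphism of $Z$ which fixes $H_2(X)$: interchange the factors of $\sxs$, or conjugate $\cpbar$.

The isotropic vectors of an indefinite unimodular form span it rationally. So we may choose $u\in H_2(X)$ with $u^2=0$ and $u\cdot\bar c>0$. Sweep $\gamma$ across a sphere representing $u$. The framing returns to itself because $u^2$ is even. This gives Wall's diffeomorphism $f_1$ of $Z$ \cite{W1}, which is the identity near $D^2\times S^2$. With the appropriate direction of sweep, it acts on homology by
$$
\xi(y)=y+(y\cdot u)S-(y\cdot S)u .
$$
Let $f_2$ be its conjugate by the exchange of rulings. It acts by the map $\zeta$ given by the same formula with $S'$ in place of $S$. The maps $\xi$ and $\zeta$ commute, so $t=f_1f_2f_1^{-1}f_2^{-1}$ lies in $T(Z)$. Both are unipotent, and hence preserve the homology orientation.

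Take $\bar x=\bar c$ if $b^+(X)=1$, and any class of positive square otherwise. In either case $\phi$ is defined for nonzero classes. Choose a lift $c$, and put $c_i=\xi^ic=c+i(\bar c\cdot u)S$. We claim that
\begin{equation}\label{flux}
\sum_i\phi_{c_i}(f_1)=\pm\SW_X(\bar c,\bar x)\neq0 .
\end{equation}
Fix an exterior datum $p$, and let $C$ be the constant for the segment from $p$ to $f_1p$. Let $h$ be the base parameter for $\phi$. Put $m_i=n_{c_i}(h,p\cup\kappa)$, for any cap with $\tau(\kappa)\geq c_i\cdot B+C$. By Proposition~\ref{window}(a), this does not depend on $\kappa$. For large $\tau(\kappa)$, the path
$$
h\;\longrightarrow\; p\cup\kappa\;\longrightarrow\; f_1p\cup\kappa=f_1(p\cup\kappa)\;\longrightarrow\; f_1h
$$
shows that $\phi_{c_i}(f_1)=m_i-m_{i-1}$. Fix a cap $\kappa_0$ with $\tau=0$. By (S3), $n_{c_i}(h,p\cup\kappa_0)=0$ for large $|i|$. Proposition~\ref{window} now gives $m_i=0$ for $i\ll0$, and $m_i=\pm\SW_X(\bar c,\bar x)$ for $i\gg0$. This proves \eqref{flux}.

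Modulo $u$ we have $\xi^i\zeta^jc\equiv c+(\bar c\cdot u)(iS+jS')$. So the classes $\xi^i\zeta^jc$ are distinct, and we may regard the part of an element of $\Z[\cS]$ supported on them as a Laurent polynomial in $\xi$ and $\zeta$. By \eqref{cocycle}, on this orbit
$$
\SW(t)=\phi(f_1f_2)-\phi(f_2f_1)=(\xi-1)\phi(f_2)-(\zeta-1)\phi(f_1).
$$
Set $\xi=1$. The first term vanishes. The second does not, because \eqref{flux} is a coefficient of $\phi(f_1)|_{\xi=1}$. Hence $\SW(t)$ is nonzero at a class with infinite orbit, and Lemma~\ref{rank} applies.
\end{proof}

\subsection{The symplectic manifolds}
We use a variant of the constructions of cohomology $\#_{2k-1}(\sxs)$'s in \cite{Ak,FPS}. Fix $k\geq1$. Let $\Sigma=P_1\cup P_2$ be a surface of genus $2$, divided into two punctured tori. Let $\Sigma'$ be a surface of genus $k+1$, containing disjoint punctured tori $Q_1,\dots,Q_{k+1}$. In each of these \emph{pieces} $V$, choose curves $a_V,b_V$ meeting once, and a parallel copy $a_V'$ of $a_V$. Draw arrows
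$$
Q_i\to P_i\quad(i=1,2),\qquad P_i\to Q_j\quad(j\neq i).
$$
To an arrow $V\to W$ associate the Lagrangian tori $a_V\times a_W$ and $a_V'\times b_W$ in $\Sigma\times\Sigma'$. Each product $P_i\times Q_j$ contains just one such pair, so all the tori are disjoint.

For each torus, let $\mu$ be its meridian, and let $\lambda$ be the product push-off of its curve in $W$. The surgery which kills $\lambda\pm\mu$ is a Luttinger surgery, and yields a symplectic manifold~\cite{ADK}. It inserts a Dehn twist of $W$, of either sign, in the monodromy along $b_V$; we choose the right-handed twists. The surgery which kills $\lambda$ will be called \emph{$0$-surgery}. Three tori have special roles:
$$
T_*=a_{Q_1}'\times b_{P_1},\qquad F=a_{P_2}\times a_{Q_3}\ \ (k\geq2),\qquad F'=a_{P_2}\times a_{Q_4}\ \ (k\geq3).
$$
Let $X_k$ be the result of Luttinger surgery on all the tori except $F$ and $F'$. It has $\chi=4k$ and $\sigma=0$.

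\begin{lemma}\label{pione}
We have $H_1(X_k)=0$. Suppose that the surgery on $T_*$, and any of the other surgeries, are replaced by $0$-surgeries. Then the result is simply connected, and remains so when $F$ and $F'$ are removed.
\end{lemma}
\begin{proof}
Let $\Omega$ be the complement of all the tori. In each surface, the complement of the chosen curves has one component containing the boundaries of all the pieces; call it the main region. For a piece $V$, let $\alpha_V,\beta_V$ be the free homotopy classes in $\Omega$ of $a_V\times\{y\}$ and $b_V\times\{y\}$, where $y$ is in the main region of the other surface. They do not depend on $y$. Together with the meridians they normally generate $\pi_1(\Omega)$.

For the two tori of an arrow $V\to W$, the loops $\lambda$ represent $\alpha_W$ and $\beta_W$. Each of these tori has a dual torus, the product of $b_V$ with a parallel copy of $b_W$ or $a_W$. The dual meets it once and misses all the other tori. So each meridian is a commutator, one of whose entries is conjugate to $\beta_V^{\pm1}$. In particular the meridians are null-homologous. Every piece is the target of an arrow along which both surgeries are done, so $H_1(X_k)=0$.

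If $\beta_V$ is trivial in the surgered manifold, then so are both meridians of any arrow $V\to W$. If both surgeries along that arrow are done, then $\alpha_W$ and $\beta_W$ are trivial too. Now $0$-surgery on $T_*$ kills $\beta_{P_1}$. Follow the arrows $P_1\to Q_j$ for $j\geq2$, and then $Q_2\to P_2\to Q_1\to P_1$. This kills every $\alpha_V$ and $\beta_V$, and hence every meridian. The arrows containing $F$ and $F'$ were not used.
\end{proof}

Let $\gamma$ be the loop $\beta_{P_1}$. It is isotopic to a core circle of the solid torus glued in at $T_*$. The product of the interior of $P_1$ with an annular neighbourhood of $b_{Q_1}$ becomes an open set $U\subset X_k$. This is the product of an interval with the mapping torus of the trefoil monodromy $t_at_b$. Hence $U$ is spin, $H_2(U)=0$, and $\gamma$ is null-homologous in $U$. The cube of the monodromy carries $b_{P_1}$ to its reverse, up to isotopy. So $U$ and $\gamma$ satisfy the hypotheses of Lemma~\ref{reverse}, and we use the framing given there.

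We modify $X_k$ in up to three ways, all away from $U$. The tori $F$ and $F'$ have duals, so they are primitive, and they become symplectic after a small perturbation of the form near them and their duals~\cite{Go}.
\begin{enumerate}
\item[(i)] If $k\geq3$, we may take the symplectic sum along $F'$ with a simply connected symplectic manifold $N$ of positive signature, containing a symplectic torus of square zero. Such manifolds exist with arbitrarily large signature~\cite{AHP}. Let $K$ be the canonical class at this stage, whether or not the sum is taken. Then $K^2>0$.
\item[(ii)] If $k\geq2$, we may do knot surgery~\cite{FS} on $F$ with the $(2,2j+1)$ torus knot $J$. We glue in $S^1\times(S^3\setminus\nu J)$, matching the circle factor, the meridian and the longitude with $a_{P_2}$, $\lambda$ and $\mu$. The degree one map which collapses the knot exterior to a solid torus identifies the homology groups before and after. The result is symplectic, with canonical class $K+2jF$. We put $j=0$ if this step is omitted.
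\item[(iii)] We blow up $d\geq1$ points in $P_2\times Q_1$, with exceptional classes $E_1,\dots,E_d$.
\end{enumerate}
Call the result $X$. It has $H_1(X)=0$, and its canonical class is
$$
c_+=K+2jF+E_1+\dots+E_d .
$$
Taubes' theorem~\cite{Ta} says that $\SW_X(c_+,\bar x)=\pm1$ if $b^+(X)>1$, or if $\bar x$ pairs positively with the symplectic class. We have $b^+(X)=1$ only when $k=1$. In that case $K$ and the symplectic class both pair positively with the square-zero symplectic surface $\{y\}\times\Sigma'$. So they lie in the same component of the positive cone. In all cases, therefore,
\begin{equation}\label{taubes}
\SW_X(c_+,K)=\pm1 .
\end{equation}

\subsection{Identifying the surgered manifolds}

\begin{proposition}\label{dissolve}
If step (i) is omitted, then $X_\gamma\cong2k\,\cp\#(2k+d)\cpbar$. If it is included, then $X_\gamma\cong N\#(2k+1)(\sxs)\#d\,\cpbar$.
\end{proposition}
\begin{proof}
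Sweeping a circle across an exceptional sphere changes its framing. Since $d\geq1$, we may therefore ignore the framings of all surgeries on circles. In particular, surgery on a null-homotopic circle is connected sum with $\sxs$. We use two classical cobordisms.

(I) Suppose that two manifolds differ by $S^1$ times an integral Dehn surgery. Then surgery on a core circle of the solid torus gives the same manifold from either one. Indeed, $S^1$ times the trace of the Dehn surgery consists of a $2$-handle and a $3$-handle, and we take the level between them. See Baykur and Sunukjian~\cite{BS}.

(II) Let $Y$ be a fibre sum of $Y_1$ and $Y_2$ along a surface $R$ of genus $l$. Then surgery on a certain circle in $Y$ gives the same manifold as surgery on $2l$ circles in $Y_1\#Y_2$. These circles represent $i_1(v)i_2(v)^{-1}$, where $v$ runs over standard generators of $\pi_1(R)$, and $i_1,i_2$ are the inclusions. Indeed, attaching $R\times D^2\times I$ to $(Y_1\sqcup Y_2)\times I$ adds a $1$-handle, $2l$ $2$-handles and a $3$-handle. This argument goes back to Mandelbaum~\cite{Ma}.

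Let $X'$ be $X$ with the surgery on $T_*$ replaced by $0$-surgery. It is simply connected by Lemma~\ref{pione}. By (I), $X_\gamma\cong X'\#(\sxs)$. Crossing changes which unknot $J$ are integral surgeries on curves in its exterior. All the intermediate manifolds are simply connected, again by Lemma~\ref{pione}. So (I) lets us undo step (ii) without changing $X'\#(\sxs)$. If step (i) was included, (II) undoes it at the cost of a summand $N\#(\sxs)$.

Now use (I) and Lemma~\ref{pione} to change the remaining tori to $0$-surgeries one at a time, including $F$ and $F'$. Let $X^0$ be the result of $0$-surgery on all the tori in $\Sigma\times\Sigma'$. It remains to show that surgery on a circle turns the simply connected manifold $X^0$ into a connected sum of $2k$ sphere bundles over $S^2$.

Let $\hat V$ be the torus obtained by capping off a piece $V$. Consider an arrow $V\to W$. We claim that its two $0$-surgeries turn $\hat V\times W$ into $\hat V\times D^2$, relative to the boundary. The surgeries are $a_V$ times surface-framed surgeries on copies of $a_W$ and $b_W$ in different fibres of $b_V\times W$. Now $b_V\times W$ is obtained from the exterior of one of the Borromean rings by $0$-framed surgery on the other two, and these two curves are their meridians. Our surgeries cancel those, and leave the exterior of an unknot whose longitude is $\partial W$. This proves the claim.

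The product $\Sigma\times\Sigma'$ is the fibre sum of $\hat P_1\times\Sigma'$ and $\hat P_2\times\Sigma'$. So $X^0$ is a fibre sum of manifolds $Y_1$ and $Y_2$ along $\Sigma'$. By the claim, the arrows $P_i\to Q_j$ turn $\hat P_i\times\Sigma'$ into $\hat P_i\times\hat Q_i$. The arrow $Q_i\to P_i$ then gives $Y_i\cong S^2\times\hat Q_i$. The curves $a_{Q_i},b_{Q_i}$ of $\Sigma'$ form a basis of $\pi_1(Y_i)=\Z^2$, and the curves in the other pieces of $\Sigma'$ are trivial there.

Apply (II), and recall that homotopic links in a $4$-manifold are isotopic. The $2k+2$ circles consist of a basis of $\pi_1(Y_1)$, a basis of $\pi_1(Y_2)$, and $2k-2$ trivial circles. Surgery on a basis of $\pi_1(S^2\times T^2)$ gives the boundary of $D^3\times T^2$ with both $1$-handles cancelled. This is the boundary of a $5$-ball with one $2$-handle, hence a sphere bundle over $S^2$. We obtain $2k$ sphere bundles in all.
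\end{proof}

\subsection{Proof of Theorem~\ref{main}}
If $2\leq m<n$, take $k=m/2$ and $d=n-m$, and omit step (i). For the last sentence of the theorem, choose $N$ with $\sigma(N)>m-n$, and put $d=\sigma(N)-(m-n)$. Since $b^+(N)$ is odd, $b^+(N)+2k+1$ takes all large even values. For large $k$ the second manifold in Proposition~\ref{dissolve} is a connected sum of projective planes, by~\cite{W2}. So in every case we may take $Z=X_\gamma$, for any allowed value of $j$.

Let $\rho$ and $H$ be given by Lemma~\ref{reverse}. We regard classes on $X$ as elements of $H^\perp$. Put $\bar x=K$ and $L=K+\R S$.

\begin{proof}[Proof of part (1)]
Take $j=0$ and $c=c_+$. Let $X_0'$ be a connected sum of copies of $\cp$, $\cpbar$ and $\sxs$ with the same intersection form as $X$ had before it was blown up. Put $X_0=X_0'\#d\,\cpbar$, and identify its homology with that of $X$, matching the exceptional classes. Positive scalar curvature gives $\SW_{X_0'}(K,K)=0$. By the blow-up formula, $\SW_{X_0}(c,K)=0$.

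The manifold $X_0\#(\sxs)$ is diffeomorphic to $Z$. Wall~\cite{W1} proved that, for $X_0$ simply connected and indefinite, every automorphism of the intersection form of $X_0\#(\sxs)$ is induced by a diffeomorphism. We may therefore choose the identification with $Z$ to extend that of $H_2(X_0)$ with $H^\perp$, and to carry the class of the sphere $\{pt\}\times S^2$ to $S$. Lemma~\ref{reverse}, applied to a circle in a ball in $X_0$, gives a second diffeomorphism $\rho_0$ of $Z$. It has the same action on homology as $\rho$, so $t=\rho\rho_0^{-1}$ lies in $T(Z)$.

The two surgery descriptions have the same line $L$. For a $c$-empty $h\in\Pi_c(L)$, Lemma~\ref{rank}, Corollary~\ref{modtwo} and \eqref{taubes} give
$$
\SW_c(t)=n_c(\rho_0h,\rho h)=n_c(h,\rho h)-n_c(h,\rho_0h)\equiv1\pmod2 .
$$
The class $c$ has infinite orbit under Wall's diffeomorphisms, as in the proof of Theorem~\ref{stab}. Lemma~\ref{rank} completes the proof.
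\end{proof}

\begin{proof}[Proof of part (2)]
Here $k\geq2$, and we let $j\geq1$ vary. Choose an area preserving diffeomorphism of $\Sigma'$ which is supported in $Q_3$ and equals $-1$, in flat coordinates, near $a_{Q_3}\cup b_{Q_3}$. Its product with the identity of $\Sigma$ preserves each of our tori. The Luttinger surgeries in $\Sigma\times Q_3$ reglue by Dehn twists of $Q_3$, and these can be chosen to commute with $-1$. We thus obtain a symplectomorphism $\psi$ of $X_k$, which persists after step (i). It fixes $K$ and sends $F$ to $-F$.

On the boundary of a neighbourhood of $F$, the map $\psi$ preserves $a_{P_2}$ and reverses $\lambda$ and $\mu$. A torus knot is strongly invertible, so $\psi$ extends over the knot surgery by the product of the identity of $S^1$ with the inversion. The collapsing map commutes with this extension up to homotopy relative to the boundary, because $H^1(S^3\setminus\nu J,\partial)=0$. So $\psi$ has the same action on homology as before.

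The support of $\psi$ misses $U$ and the points that were blown up. Hence $\psi$ defines a diffeomorphism of $Z$ which commutes with $\rho$ and is the identity on $U_\gamma$. It preserves $L$, and exchanges $c_+$ with
$$
c_-=K-2jF+E_1+\dots+E_d .
$$
By \eqref{taubes}, both classes have Seiberg--Witten invariant $\pm1$ on $X$. Both are fixed by $\rho$, so Corollary~\ref{modtwo} gives
$$
\phi_{c_+}(\rho)\equiv\phi_{c_-}(\rho)\equiv1,\qquad\phi_{c_+}(\psi^2)\equiv0\pmod2 .
$$
The diffeomorphism type of $Z$ does not depend on $j$. The class $c_+-c_-=4jF$ has divisibility $4j$, so different values of $j$ give different orbits of pairs. By Lemma~\ref{fp}, $M(Z)$ is not finitely presented.
\end{proof}

\subsection{Discussion}\label{disc}
One would like to know that every closed simply connected $4$-manifold has an exotic diffeomorphism, and we do not prove this. Reversing orientation, Theorem~\ref{main}(1) covers $m\cp\#n\cpbar$ whenever $m\neq n$ and the smaller of the two is positive and even. When $b^+$ and $b^-$ are both odd, there are no classes of formal dimension $-1$ in either orientation, so the counts used here give nothing. In particular, we do not answer the question of~\cite{KPT} about $\cp$ and $\sxs$. The case $m=2$ of part (2) also remains open, apart from $n=10$~\cite{BT}.

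The closest missing cases are $\#_m(\sxs)$, and $m\cp\#m\cpbar$ for small even $m$. Our proof needs one blow-up because Lemma~\ref{reverse} prescribes a framing of $\gamma$, and the cobordisms in Proposition~\ref{dissolve} need not respect it. Theorem~\ref{stab} needs no blow-up, and applies to any simply connected symplectic $X$ with $b^+=1$, $b^-\geq1$, $K^2>0$ and $K\cdot[\omega]>0$. An exotic symplectic $\sxs$ has been announced in~\cite{Pen}. Granting that result, some manifold homeomorphic to $\#_2(\sxs)$ has a group $T$ which surjects onto $\Z^\infty$. We do not know whether that manifold is the standard one.

\end{document}
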